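\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}

\begin{document}
\title{Homoclinic points and the Poisson boundary of heavy-tailed random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For random walks with a finite first moment, Kaimanovich determined the Poisson boundaries of the lattices $\Z^2\rtimes\Z$ in Sol and of the solvable Baumslag--Solitar groups. For symmetric walks they are trivial. Erschler showed in 2004 that symmetric walks with heavier tails can have a nontrivial boundary. Apart from specially constructed measures, that boundary has remained unidentified.

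We describe it for every step distribution of finite entropy. When the projection to $\Z$ is transient and the translation parts satisfy a mild condition, the boundary is a torus or a solenoid. The group acts on it by a hyperbolic automorphism and by translations through homoclinic points. No moment of the jumps in $\Z$ is needed. For a general measure, the boundary is the germ of a possibly divergent series of homoclinic points, and an example shows that a compact group does not always suffice. The results extend to the homoclinic group of any expansive algebraic action of a countable group. In particular, they cover lamplighter walks with finite abelian lamps that fail to stabilize.
\end{abstract}

\begin{IEEEkeywords}
Poisson boundary, polycyclic groups, conditional entropy, homoclinic points, heavy tails
\end{IEEEkeywords}

\section{Introduction}

The Poisson boundary of a random walk records what can still be learned about the beginning of the walk from its position in the remote future. Entropy reduces the identification of this boundary to a question about description length. A candidate is the whole boundary exactly when, given the candidate, the position at time $n$ can be described with $o(n)$ further bits \cite{KV,Der,Kai00}.

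Two things are needed to use this criterion: a candidate, and a short description. Traditionally both have come from laws of large numbers, and so have needed moment assumptions. Recent work removes the moments from the second step for hyperbolic groups \cite{CFFT} and for wreath products \cite{FS}. For amenable groups, however, heavy tails can already defeat the first step. Frisch and Silva \cite{FS} write:
\begin{quotation}
{\small The description of the Poisson boundary seems more challenging in the case where there is no stabilization of the lamp configurations, as there are not even any known candidates for the Poisson boundary.}
\end{quotation}
The same difficulty occurs in the simplest polycyclic groups of exponential growth.

\subsection{Random walks on abelian-by-cyclic groups}

Let $A\in GL_d(\Z)$ be hyperbolic, so that no eigenvalue has modulus one. A random walk on $\Z^d\rtimes_A\Z$ with iid increments $(v_j,\sigma_j)$ is at $(b_n,S_n)$ at time $n$, where
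\begin{equation}\label{eq:walk}
S_n=\sum_{j=1}^n\sigma_j,\qquad b_n=\sum_{j=1}^nA^{S_{j-1}}v_j .
\end{equation}
Replacing $\Z^d$ by $\Z[1/q]$ and $A$ by multiplication by an integer $q\ge2$ gives the Baumslag--Solitar group $BS(1,q)$.

With a finite first moment, the boundary is determined by the drift of $S_n$ \cite{Kai91}; see also \cite{Bro,BT}. A nonzero drift contracts one component of $b_n$, and the limit of that component is the boundary. With zero drift the boundary is trivial.

With an infinite first moment, $S_n$ can be transient and still change sign infinitely often. Then both components of $b_n$ are expanded without bound. Erschler \cite{Er04} proved that every finitely generated solvable group that is not virtually nilpotent has a symmetric walk with nontrivial boundary. She noted that for polycyclic groups this boundary has no ready interpretation in the ambient Lie group. Erschler and Kaimanovich \cite{EK} later described the boundary by means of trees for measures built as in \cite{FHTV}. As far as we know, no description was available even when $v_j$ is bounded and $\sigma_j$ has a symmetric power law of index below one.

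\subsection{Homoclinic points and short descriptions}

Write $v=\pi_-v+\pi_+v$ for the contracting and expanding components of $v$. If $v$ is an integer vector, then
\begin{equation}\label{eq:key}
\pi_-v\equiv-\pi_+v\pmod{\Z^d}.
\end{equation}
The left side is contracted by positive powers of $A$, and the right side by negative powers. So this point of the torus is \emph{homoclinic}: its orbit tends to zero in both directions. On the torus, the terms of (\ref{eq:walk}) therefore become small whenever $|S_{j-1}|$ is large, whatever its sign. This supplies the candidate.

Series of homoclinic points are a classical means of coding algebraic dynamical systems \cite{Ver,LS,CL}. From that point of view a torus and a space of lamp configurations are objects of the same kind, with finitely supported configurations as the homoclinic points of the latter. For lamplighters, the identification of the boundary with the limit configuration was conjectured in \cite{KV} and proved in increasing generality in \cite{Er11,LP,FS}.

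Our short description starts as in \cite{FS}, whose method is related to the pin-down argument of \cite{CFFT}: it lists a coarse trajectory and the rare large increments. Two further issues arise here. Homoclinic points have infinite tails that overlap, and we do not assume that the series converges. Summability and expansiveness deal with the first, and a prediction lemma deals with the second.

\subsection{Outline}

Section~\ref{sec:main} gives the definitions, the results and an example. Section~\ref{sec:max} shows that a boundary of homoclinic type, whenever it exists, is maximal. Section~\ref{sec:suff} gives two conditions for its existence and derives the torus and solenoid theorems. Section~\ref{sec:germ} treats all measures of finite entropy. Section~\ref{sec:obs} constructs a walk for which no compact group can serve. Routine verifications are in the appendices.

\section{Main results}\label{sec:main}

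\subsection{The boundary and its entropy}

Let $\mu$ be a probability measure of finite entropy on a countable group $G$. Let $g_1,g_2,\ldots$ be iid with law $\mu$, and put $w_n=g_1\cdots g_n$ and $\cF_n=\sigma(g_1,\ldots,g_n)$. Let $\theta$ be the shift on the sequence of increments. All $\sigma$-fields are taken modulo null sets.

A function $\Phi$ on $G$ is harmonic if $\Phi(g)=E[\Phi(gg_1)]$. The \emph{Poisson $\sigma$-field} $\cP$ is generated by the limits $\lim_n\Phi(w_n)$ for bounded harmonic $\Phi$.

\begin{definition}
An \emph{equivariant point} in a standard Borel $G$-space is a measurable function $\zeta$ of the increments, with values in that space, such that $\zeta=g_1\cdot(\zeta\circ\theta)$ almost surely. The space, with the law of $\zeta$, \emph{is the Poisson boundary} if $\sigma(\zeta)=\cP$.
\end{definition}

Equivariant points are Furstenberg's $\mu$-boundaries \cite{Fur}. Each is $\cP$-measurable, and there is always one that generates $\cP$. We use two published facts.
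\begin{itemize}
\item[(F1)] \cite{KV,Der} The asymptotic entropy $h(\mu)=\lim H(w_n)/n=\inf H(w_n)/n$ satisfies $I(g_1,\ldots,g_n;\cP)=nh(\mu)$ for all $n$.
\item[(F2)] \cite[Section 4]{Kai00} For an equivariant point $\zeta$, the limit of $H(w_n|\zeta)/n$ exists. It is zero if and only if $\sigma(\zeta)=\cP$.
\end{itemize}

\subsection{Homoclinic modules}\label{sec:modules}

Let $\T=\R/\Z$ and $e(x)=\exp(2\pi ix)$. For $x\in\T^k$, let $|x|$ be its distance to zero in the maximum norm. Let a countable group $\Gamma$ act on a countable set $\cS$ of \emph{sites}. It then acts on $\Omega=(\T^k)^{\cS}$ by $(\gamma x)_s=x_{\gamma^{-1}s}$. Put
$$\|x\|_1=\sum_s|x_s|,\qquad \|x\|_\infty=\sup_s|x_s|.$$
Except in Theorem~\ref{thm:max} and its proof, $\cS=\Gamma$ with left multiplication.

\begin{definition}
A \emph{homoclinic module} is a countable $\Gamma$-invariant subgroup $M\subset\Omega$ that is
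\begin{itemize}
\item \emph{summable}: $\|a\|_1<\infty$ for every $a\in M$;
\item \emph{separated}: for some $\epsilon>0$, every nonzero $a\in M$ has $\|a\|_\infty>\epsilon$.
\end{itemize}
\end{definition}

The group $G=M\rtimes\Gamma$ acts on $\Omega$ by $(a,\gamma)x=a+\gamma x$. For a walk on $G$ we write
$$g_j=(a_j,\sigma_j),\qquad w_n=(b_n,\gamma_n),\qquad b_n=\sum_{j=1}^n\gamma_{j-1}a_j .$$
We call $(\gamma_n)$ the \emph{base walk}, and let $\eta$ be an equivariant point generating its Poisson $\sigma$-field. If $\Gamma$ is abelian, $\eta$ is constant.

The following examples are verified in Appendix~\ref{app:ex}.
\begin{itemize}
\item[(a)] \emph{The torus.} Let $V=\Z^d$, let $A\in GL_d(\Z)$ be hyperbolic, and let $X=\T^d$. Identify $x\in X$ with $(A^{-s}x)_{s\in\Z}$. Put $\iota(v)=\pi_-v \bmod\Z^d$.

\item[(b)] \emph{The solenoid.} Let $V=\Z[1/q]$, let $A$ be multiplication by $q$, and let $X=\{x\in\T^\Z:x_{s-1}=qx_s\text{ for all }s\}$. Put $\iota(v)=(q^{-s}v\bmod1)_{s\in\Z}$.

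\item[(c)] \emph{Lamps.} Let $X=L^\Gamma$ for a finite subgroup $L\subset\T^k$, and let $M$ consist of the finitely supported configurations. Then $G=L\wr\Gamma$.

\item[(d)] \emph{Expansive actions.} Let $\Gamma$ act expansively by automorphisms of a compact metrizable abelian group $X$, and let $M=\{x\in X:\gamma x\to0\text{ as }\gamma\to\infty\}$.
\end{itemize}
In (a) and (b), $\iota$ is an equivariant isomorphism of $V$ onto a homoclinic module. In (a), $\|\iota(v)\|_1\le C\log(2+|v|)$. In (b), $\|\iota(v)\|_1$ is at most a constant times the number of nonzero base-$q$ digits of $|v|$.

\subsection{Main results}

The first result concerns the walk (\ref{eq:walk}).

\begin{theorem}\label{thm:torus}
Let $V,A,X,\iota$ be as in (a) or (b), and let $\mu$ be a measure of finite entropy on $V\rtimes_A\Z$. If $(S_n)$ is recurrent, the Poisson boundary is trivial.

Suppose that $(S_n)$ is transient. Let $r$ be an integer Laurent polynomial such that $r(A)$ is injective on $V$ and
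\begin{equation}\label{eq:cond}
E\|\iota(r(A)v_1)\|_1<\infty .
\end{equation}
Then $\xi=\lim_n\iota(r(A)b_n)$ exists almost surely. The space $X$, with the law of $\xi$ and the action $(v,i)x=\iota(r(A)v)+A^ix$, is the Poisson boundary.
\end{theorem}
{\em Proof:} See Section~\ref{sec:conv}.
\vspace{0.1in}

For the torus, one may take $r=1$ whenever $E\log(2+|v_1|)<\infty$. The freedom to choose $r$ covers the measures supported on powers of generators, a standard heavy-tailed family \cite{SZ}.

\begin{corollary}\label{cor:powers}
Let $s_1,\ldots,s_l$ generate a group $V\rtimes_A\Z$ from (a) or (b). For $\alpha>0$, let $\mu$ be proportional to
$$\sum_{i=1}^l\sum_{m\in\Z}(1+|m|)^{-1-\alpha}\delta_{s_i^m}.$$
The Poisson boundary is trivial for $\alpha\ge1$. For $\alpha<1$ it is the torus in case (a) and the solenoid in case (b).
\end{corollary}
{\em Proof:} See Section~\ref{sec:conv}.
\vspace{0.1in}

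These statements rest on a maximality theorem, which assumes neither moments nor convergence.

\begin{theorem}\label{thm:max}
Let $M$ be a homoclinic module over any countable $\Gamma$-set of sites, and let $\mu$ be a measure of finite entropy on $M\rtimes\Gamma$. If $\xi$ is an equivariant point in $\Omega$, then $\cP=\sigma(\xi,\eta)$.
\end{theorem}
{\em Proof:} See Section~\ref{sec:max}.
\vspace{0.1in}

In general the series $\sum_j\gamma_{j-1}a_j$ diverges. If the base walk is transient, we can still sum any finite number of kinds of terms and keep an unordered list of the others. For a finite set $B\subset M$, define
$$\xi^B=\sum_{j:\,a_j\in B}\gamma_{j-1}a_j,\qquad
\Pi^B(s,c)=\#\{j:\gamma_{j-1}=s,\ a_j=c\}\quad(s\in\Gamma,\ c\notin B).$$
The series $\xi^B$ converges by Lemma~\ref{lem:conv} below. If $B\subset B'$, then $(\xi^B,\Pi^B)$ determines $(\xi^{B'},\Pi^{B'})$. Two paths have the same \emph{germ} if these pairs agree for some finite $B$. The next theorem says that the boundary consists of the measurable functions of the germ and of $\eta$.

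\begin{theorem}\label{thm:germ}
Let $M$ be a homoclinic module and let $\mu$ be any measure of finite entropy on $M\rtimes\Gamma$. If the base walk is recurrent, $\cP$ is trivial. If it is transient, then
\begin{equation}\label{eq:germ}
\cP=\bigcap_{B\subset M\ {\rm finite}}\sigma(\xi^B,\Pi^B,\eta).
\end{equation}
\end{theorem}
{\em Proof:} See Section~\ref{sec:germ}.
\vspace{0.1in}

It remains to ask when the germ can be replaced by a point of a compact group. In the basic examples, a single stationary measure other than Haar measure is enough. Recall that $\nu$ is stationary if $\sum_g\mu(g)g\nu=\nu$.

\begin{theorem}\label{thm:alt}
Consider (a) with the characteristic polynomial of $A$ irreducible over $\mathbb Q$, or (b), or (c) with $L$ of prime order and $\Gamma=\Z^d$. Let $\mu$ have finite entropy and support generating $G$. Suppose that $X$ carries a stationary probability measure other than Haar measure. Then the Poisson boundary is, respectively, a $d$-torus, the solenoid, or $L^{\Z^d}$. The group $\Gamma$ acts on it by automorphisms, and $M$ acts by homoclinic translations.
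\end{theorem}
{\em Proof:} See Section~\ref{sec:stat}.
\vspace{0.1in}

Some hypothesis of this kind cannot be avoided.

\begin{theorem}\label{thm:obs}
For every hyperbolic $A\in GL_d(\Z)$, there is a symmetric generating measure of finite entropy on $\Z^d\rtimes_A\Z$ with the following properties. Its Poisson boundary is nontrivial. For no Borel action on a compact metrizable abelian group, with $\Z^d$ acting nontrivially by translations, is there an equivariant point.
\end{theorem}
{\em Proof:} See Section~\ref{sec:obs}.

\subsection{An example and comparison to the first moment case}

Take $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. With probability $1/2$, make one of the four moves $(\pm e_i,0)$, chosen uniformly. Otherwise move by $(0,m)$, with probability proportional to $(1+|m|)^{-3/2}$. The base walk is transient and unbounded in both directions. Neither $\pi_-b_n$ nor $\pi_+b_n$ converges in $\R^2$. By (\ref{eq:key}), the boundary point is
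$$\xi=\sum_{j:\,S_{j-1}\ge0}A^{S_{j-1}}\pi_-v_j-\sum_{j:\,S_{j-1}<0}A^{S_{j-1}}\pi_+v_j\pmod{\Z^2}.$$
Each of these two sums converges in $\R^2$. Each depends on where the base is cut, but moving the cut changes their difference by an integer vector.

For a walk with a finite first moment and positive drift, $\pi_-b_n$ itself converges in the contracting line. That line injects into the torus, so Theorem~\ref{thm:torus} recovers the boundary of \cite{Kai91}. Negative drift gives the expanding line. The two classical boundaries are thus the stable and unstable leaves through the origin of one torus.

\section{Two-part description of the walk: maximality}\label{sec:max}

This section proves Theorem~\ref{thm:max}. By (F2), it suffices to show that $H(w_n|\xi,\eta)=o(n)$.

\subsection{Proof strategy}

We describe $w_n$ to a decoder who knows $\xi$ and $\eta$.
\begin{itemize}
\item Cut time into blocks of length $t$. Give the base position at the end of each block, and list the rare blocks with a large translation part.
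\item Let the decoder use $\xi$ to estimate the remaining part of $b_n$ at the sites near those base positions. Correct the few estimates that are wrong.
\item Give approximate values at the few distant sites where many tails could accumulate.
\end{itemize}
The decoder then knows an element of $M$ to within $\epsilon/2$ at every site, and separation determines it.

\subsection{Encoding the coarse trajectory}

Fix $t$ and let $n=Nt$. Put $\tau_i=\gamma_{it}$, and let $c_i\in M$ be the translation part of $g_{(i-1)t+1}\cdots g_{it}$. Then $b_n=\sum_{i=1}^N\tau_{i-1}c_i$.

For a finite nonempty $B\subset M$, let $\bar c_i$ be a fixed symbol $*$ if $c_i\in B$, and $c_i$ otherwise. Since $H(c_1)\le tH(\mu)<\infty$, we can choose $B$ with $H(\bar c_1)\le1$. The first part of the description is
$$D=(\tau_1,\ldots,\tau_N,\bar c_1,\ldots,\bar c_N).$$
Equivariance gives $\tau_{i-1}^{-1}\eta=\eta\circ\theta^{(i-1)t}$. Hence
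$$H(\tau_i|\tau_{i-1},\eta)\le H(\tau_{i-1}^{-1}\tau_i\,|\,\tau_{i-1}^{-1}\eta)=H(\gamma_t|\eta),$$
and the chain rule gives
\begin{equation}\label{eq:D}
H(D|\eta)\le N\big(H(\gamma_t|\eta)+1\big).
\end{equation}
Write $b_n=b'+b''$, where $b'$ collects the terms with $c_i\in B$. Both $b''$ and $\gamma_n$ are functions of $D$. Only $b'$ remains to be described.

\subsection{Predicting the effect of the future}

For every $n$ and every site $s$, equivariance says that
\begin{equation}\label{eq:split}
\xi_s=(b_n)_s+(\xi\circ\theta^n)_{\gamma_n^{-1}s}.
\end{equation}
The last term need not be small. We show that it is nearly deterministic, in the spirit of the centering of independent products in \cite{Csi}. Define
$$p(s)=\min_{x\in\T^k}P(|\xi_s-x|>\epsilon/2),$$
and let $m(s)$ be a minimizer. It exists by compactness and lower semicontinuity.

\begin{lemma}\label{lem:pred}
For every site $s$, $E[p(\gamma_n^{-1}s)]\to0$.
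\end{lemma}
{\em Proof:} Since $\xi_s$ is a function of the increments, there are $\cF_n$-measurable $Z_n\in\T^k$ that converge to $\xi_s$ in probability. The variable $\xi\circ\theta^n$ is independent of $\cF_n$ and has the law of $\xi$. By (\ref{eq:split}) and the definition of $p$,
$$P(|\xi_s-Z_n|>\epsilon/2\mid\cF_n)\ge p(\gamma_n^{-1}s).$$
Take expectations. \hfill$\Box$

\subsection{Encoding the corrections}

The function $u(s)=\max_{c\in B}|c_s|$ is summable. Choose a finite nonempty $F\subset\cS$ with $\sum_{s\notin F}u(s)\le1$. Neither $B$ nor $F$ depends on $N$. Fix also a finite $\epsilon/2$-net $Q\subset\T^k$, which does not depend on $t$.

\subsubsection{Nearby sites}
Let $R=\bigcup_{i=1}^N\tau_{i-1}F$. At $s\in R$, the decoder estimates $b'_s$ by
$$y_s=\xi_s-b''_s-m(\tau_N^{-1}s).$$
By (\ref{eq:split}), the error is $y_s-b'_s=(\xi\circ\theta^n)_{\tau_N^{-1}s}-m(\tau_N^{-1}s)$.

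For $1\le i\le N$ and $f\in F$, define a symbol $K_{i,f}$ at the site $s=\tau_{i-1}f$. It is $*$ if $|y_s-b'_s|\le\epsilon/2$. Otherwise it is the first point of $Q$ within $\epsilon/2$ of $b'_s$. Conditioning on $\cF_n$ gives
$$P(K_{i,f}\ne*)=E[p(\tau_N^{-1}\tau_{i-1}f)]=E[p(\gamma_{(N-i+1)t}^{-1}f)].$$
Let $\rho_N$ be the average of these $N|F|$ probabilities. By Lemma~\ref{lem:pred}, $\rho_N\to0$. Let $h_2$ be the binary entropy function. Subadditivity and concavity show that the array $K=(K_{i,f})$ satisfies
\begin{equation}\label{eq:K}
H(K)\le N|F|\big(h_2(\rho_N)+\rho_N\log|Q|\big)=o(N).
\end{equation}

\subsubsection{Distant sites}
At every site, $|b'_s|\le U(s)$, where $U(s)=\sum_{i=1}^Nu(\tau_{i-1}^{-1}s)$. If $s\notin R$, then $\tau_{i-1}^{-1}s\notin F$ for every $i$. Therefore $\sum_{s\notin R}U(s)\le N$. It follows that
$$R'=\{s\notin R:U(s)>\epsilon/2\}$$
has at most $2N/\epsilon$ elements. This set is a function of $D$. Let $K'$ list, for each $s\in R'$, the first point of $Q$ within $\epsilon/2$ of $b'_s$. Then
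\begin{equation}\label{eq:Kprime}
H(K'|D)\le(2N/\epsilon)\log|Q|.
\end{equation}
Outside $R\cup R'$, the estimate $0$ is within $\epsilon/2$ of $b'_s$.

\subsection{Putting the parts together}

From $(\xi,D,K,K')$, the decoder obtains $z\in\Omega$ with $\|z-b'\|_\infty\le\epsilon/2$. By separation, at most one element of $M$ is this close to $z$. So $b'$, and with it $w_n$, is determined. Adding (\ref{eq:D}), (\ref{eq:K}) and (\ref{eq:Kprime}) gives
$$\lim_{N\to\infty}\frac{H(w_{Nt}|\xi,\eta)}{Nt}\le\frac{H(\gamma_t|\eta)+1+(2/\epsilon)\log|Q|}{t}.$$
The left side does not depend on $t$. The right side tends to zero as $t\to\infty$, by (F2) for the base walk. This proves Theorem~\ref{thm:max}. \hfill$\Box$

\section{Conditions for a compact boundary: sufficiency}\label{sec:suff}

In view of Theorem~\ref{thm:max}, we only have to produce an equivariant point. We do so first from the series itself and then from a stationary measure.

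\subsection{Summing the series}\label{sec:conv}

\begin{lemma}\label{lem:conv}
If the base walk is recurrent, $\cP$ is trivial. If it is transient and $E\|a_1\|_1<\infty$, then $\sum_j\gamma_{j-1}a_j$ almost surely converges absolutely at every site, and its sum is an equivariant point.
\end{lemma}
{\em Proof:} Suppose the base walk is recurrent. Observed at the successive returns of $\gamma_n$ to the identity, $w_n$ is a random walk on the abelian group $M$. Each limit $\lim\Phi(w_n)$ can be computed along this walk, so it is constant by the Hewitt--Savage law.

Suppose it is transient. The Green function $\mathcal G(\gamma)=\sum_{n\ge0}P(\gamma_n=\gamma)$ is bounded by its value $\mathcal G_0<\infty$ at the identity. Since $a_j$ is independent of $\gamma_{j-1}$,
$$E\sum_j|(\gamma_{j-1}a_j)_s|=\sum_{\gamma}\mathcal G(\gamma)\,E|(a_1)_{\gamma^{-1}s}|\le\mathcal G_0\,E\|a_1\|_1<\infty .$$
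Separating the first term of the series gives equivariance. \hfill$\Box$
\vspace{0.1in}

The function $(a,\gamma)\mapsto\|a\|_1$ is subadditive on $G$. So the lemma and Theorem~\ref{thm:max} apply, for example, to every walk with a finite first moment and transient base on a finitely generated subgroup of $G$.

\vspace{0.1in}
{\em Proof of Theorem~\ref{thm:torus}:} The group $M=\iota(r(A)V)$ is an invariant subgroup of $\iota(V)$, so it is a homoclinic module. The map $(v,i)\mapsto(\iota(r(A)v),i)$ is an isomorphism onto $M\rtimes\Z$. Apply Lemma~\ref{lem:conv} and Theorem~\ref{thm:max}. The limit lies in $X$ because $X$ is closed, and $\eta$ is constant. \hfill$\Box$

\vspace{0.1in}
{\em Proof of Corollary~\ref{cor:powers}:} The entropy is finite. Write $s_i=(u_i,j_i)$. Some $j_i$ is nonzero, since the $s_i$ generate. Near $y=0$, the quantity $1-E[e(y\sigma_1)]$ is comparable to $|y|^\alpha$ if $\alpha<1$, and is $O(|y|)$ if $\alpha\ge1$. By the Chung--Fuchs criterion \cite[Section 8]{Spi}, the base walk is transient exactly when $\alpha<1$.

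Take $r(z)=\prod_{i:\,j_i\ne0}(z^{j_i}-1)$. No eigenvalue of $A$ is a root of unity, so $r(A)$ is injective. The translation part $u_{i,m}$ of $s_i^m$ satisfies
$$(A^{j_i}-I)u_{i,m}=(A^{mj_i}-I)u_i\qquad(m\in\Z).$$
The norm $\|\cdot\|_1$ is shift invariant. So if $j_i\ne0$, then $\|\iota(r(A)u_{i,m})\|_1\le2^l\|\iota(u_i)\|_1$ for all $m$. If $j_i=0$, then $u_{i,m}=mu_i$ and this norm is $O(\log(2+|m|))$. Thus (\ref{eq:cond}) holds. \hfill$\Box$

\subsection{Starting from a stationary measure}\label{sec:stat}

\begin{lemma}\label{lem:const}
Let $\Gamma$ be abelian and let the support of $\mu$ generate $G$. If $M$ acts trivially on a $G$-space, then every equivariant point $\zeta$ in that space is almost surely equal to one $\Gamma$-fixed point.
\end{lemma}
{\em Proof:} For bounded Borel $\psi$, put $\Psi(\gamma)=E[\psi(\gamma\zeta)]$. Then $E[\psi(\zeta)|\cF_n]=\Psi(\gamma_n)$, so $\psi(\zeta)=\lim\Psi(\gamma_n)$. This limit is constant by the Hewitt--Savage law. Hence $\zeta$ is constant. By equivariance, its value is fixed by every possible $\sigma_1$. \hfill$\Box$

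\vspace{0.1in}
{\em Proof of Theorem~\ref{thm:alt}:} In the three cases, let $f\in\Z\Gamma$ be the characteristic polynomial of $A$, the polynomial $z-q$, and the constant $|L|$. Then $fX=0$. The group
$$X_f=\{x\in\T^\Gamma:fx=0\}$$
is respectively a $d$-torus, the solenoid, and a copy of $L^{\Z^d}$. In each case $f$ is invertible in $\ell^1(\Gamma)$, and the sum $f(1)$ of its coefficients is nonzero.

Let $\nu$ be the given stationary measure. Since it is not Haar measure, some nonzero character $\chi:X\to\T$ has $\int e(\chi)\,d\nu\ne0$. Define the equivariant homomorphism $J:X\to X_f$ by $J(x)_s=\chi(s^{-1}x)$.

\subsubsection{$J(M)$ is a homoclinic module isomorphic to $M$}
The character $\chi$ is a finite integer combination of coordinates, so $J(M)$ is summable. It is separated because it lies in $X_f$; see Appendix~\ref{app:ex}. We check that $J$ is injective on $M$.

In (a), regard $\chi$ as an integer row vector, and suppose $J(\iota(v))=0$. The real numbers $\chi A^j\pi_-v$ are integers that tend to zero as $j\to\infty$, so they vanish for large $j$. By irreducibility, any $d$ consecutive vectors $\chi A^j$ are linearly independent. Hence $\pi_-v=0$, and so $\iota(v)=0$. In (b), $J(\iota(v))=\iota(cv)$ for a fixed nonzero $c\in\Z[1/q]$. In (c), $J$ acts on $M$ as multiplication by a nonzero Laurent polynomial over a field.

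\subsubsection{The equivariant point}
By stationarity, the bounded functions
$$\Phi_s(g)=\int e\big(J(gx)_s\big)\,d\nu(x)\qquad(s\in\Gamma)$$
are harmonic. Let $\phi_s=\lim\Phi_s(w_n)$. The identity $\Phi_s((a,\gamma)g)=e(J(a)_s)\Phi_{\gamma^{-1}s}(g)$ gives
\begin{equation}\label{eq:phi}
\phi_s=e(J(a_1)_s)\,(\phi\circ\theta)_{\sigma_1^{-1}s}.
\end{equation}
By Lemma~\ref{lem:const}, all the $|\phi_s|$ are equal to one deterministic number $c$. It is positive, since at the identity site $E[\phi_s]=\int e(\chi)\,d\nu\ne0$. Write $\phi_s=c\,e(\xi_s)$. By (\ref{eq:phi}), $\xi$ is an equivariant point in $\T^\Gamma$ for the action $(a,\gamma)x=J(a)+\gamma x$.

\subsubsection{Moving the point into $X_f$}
Since $fJ(a_1)=0$, we have $f\xi=\sigma_1((f\xi)\circ\theta)$. By Lemma~\ref{lem:const}, $f\xi$ is a deterministic constant sequence. As $f(1)\ne0$, there is a constant sequence $x_0$ with $fx_0=f\xi$. Then $\xi-x_0$ is an equivariant point in $X_f$. By Theorem~\ref{thm:max}, it generates $\cP$. \hfill$\Box$

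\section{General measures of finite entropy}\label{sec:germ}

This section proves Theorem~\ref{thm:germ}. The recurrent case is in Lemma~\ref{lem:conv}, so assume that the base walk is transient. Put $\cA_B=\sigma(\xi^B,\Pi^B,\eta)$ and $\cA=\bigcap_B\cA_B$. We show that $\cA_B$ is the boundary of a walk on a larger group, and that the excess entropy of that walk vanishes as $B$ grows.

\subsection{Keeping the large terms separate}

Let $\Lambda$ be the wreath product over $\Gamma$ whose lamp group is the free abelian group on the set $M$. Its elements are pairs $(\ell,\gamma)$, with $\ell:\Gamma\times M\to\Z$ finitely supported. It acts on the sites through its projection to $\Gamma$, and $M$ is a homoclinic module for this action. There is a homomorphism
$$M\rtimes\Lambda\to M\rtimes\Gamma,\qquad (a,(\ell,\gamma))\mapsto\Big(a+\sum_{s,c}\ell(s,c)\,sc,\ \gamma\Big).$$
Lift the increment $g_j$ to
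$$\tilde g_j=\begin{cases}(a_j,(0,\sigma_j))&\text{if }a_j\in B,\\ (0,(\delta_{(1_\Gamma,a_j)},\sigma_j))&\text{if }a_j\notin B.\end{cases}$$
The variables $g_j$ and $\tilde g_j$ determine each other. So the law $\mu_B$ of $\tilde g_j$ has finite entropy.

Frisch and Silva \cite[Theorem 1.3]{FS} proved the following. For a walk of finite entropy on a wreath product of nontrivial countable groups, if the lamps stabilize almost surely, then the Poisson boundary is generated by the limit configuration and the Poisson boundary of the base. Our walk on $\Lambda$ changes only the lamp at its current position. By transience its lamps stabilize, and the limit is $\Pi^B$. Its Poisson $\sigma$-field is therefore $\sigma(\Pi^B,\eta)$.

The series $\xi^B$ converges by Lemma~\ref{lem:conv}, applied with $a_j$ replaced by $a_j1_{\{a_j\in B\}}$. Its sum is an equivariant point for the lifted walk. Theorem~\ref{thm:max}, with base group $\Lambda$, now shows that the Poisson $\sigma$-field of the lifted walk is $\cA_B$. Bounded harmonic functions pull back under the homomorphism, so $\cP\subset\cA_B$. Hence $\cP\subset\cA$.

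\subsection{Removing the excess entropy}

Fix $t$. Let $Y_B$ be $*$ if $a_1,\ldots,a_t$ all lie in $B$, and $(g_1,\ldots,g_t)$ otherwise. The product $\tilde g_1\cdots\tilde g_t$ is a function of $(w_t,Y_B)$. By (F1),
$$h(\mu_B)\le\frac{H(w_t)+H(Y_B)}{t}.$$
Since $H(g_1,\ldots,g_t)<\infty$, we have $H(Y_B)\to0$ as $B$ increases to $M$. Letting $B$ grow and then $t\to\infty$ gives $\inf_Bh(\mu_B)\le h(\mu)$. Using (F1) for both walks,
$$I(g_1,\ldots,g_n;\cA)\le\inf_B\,nh(\mu_B)\le nh(\mu)=I(g_1,\ldots,g_n;\cP).$$
These quantities are finite and $\cP\subset\cA$. So $\cA$ is conditionally independent of $\cF_n$ given $\cP$. For an event $W\in\cA$, this means that $P(W|\cP\vee\cF_n)=P(W|\cP)$. As $n\to\infty$, the left side tends to $1_W$. Thus $W\in\cP$, which proves (\ref{eq:germ}). \hfill$\Box$

\section{Conditions for a compact boundary: an obstruction}\label{sec:obs}

This section proves Theorem~\ref{thm:obs}. We add rare translations that randomize every character of $\Z^d$ at a finite cost in entropy.

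\subsection{The measure}

\begin{lemma}\label{lem:bias}
For every $T\ge1$, there is a symmetric multiset $W\subset\Z^d$ with $|W|\le C_dT$ such that
$$\Big|\frac1{|W|}\sum_{v\in W}e(\langle y,v\rangle)\Big|\le\frac12\qquad\text{for all }y\in\T^d\text{ with }|y|\ge\exp(-T).$$
\end{lemma}
{\em Proof:} See Appendix~\ref{app:bias}.
\vspace{0.1in}

For $k\ge1$, let $W_k$ be such a multiset for $T=512^k$. Let $W_0=\{0,\pm e_1,\ldots,\pm e_d\}$. An increment is drawn as follows.
\begin{itemize}
\item With probability $1/2$ it is a \emph{base move} $(0,m)$, where $m$ has law proportional to $(1+|m|)^{-3/2}$.
\item For each $k\ge0$, with probability $2^{-k-2}$ it is a \emph{move of type $k$}. This is $(v,0)$ with $v$ uniform on $W_k$.
\end{itemize}
This measure is symmetric and generating, and its base walk is transient. Its entropy is finite because $\log|W_k|=O(k)$. Let $\mathcal T$ be generated by the types of all the steps and the values of all the base moves. Here $b_n\in\Z^d$ is as in (\ref{eq:walk}).

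\subsection{No character survives}

Let $n_k$ be the time of the first move of type $k$. By Markov's inequality, $P(n_k>4^k)\le2^{2-k}$. The probability that some base move among the first $4^k$ steps exceeds $64^k$ in size is $O(2^{-k})$. By the Borel--Cantelli lemma, almost surely $|S_{n_k}|\le256^k$ for all large $k$.

Fix a nonzero $y\in\T^d$. There is a constant $C$ with $|(A^\top)^sy|\ge C^{-|s|}|y|$ for all $s\in\Z$. So $|(A^\top)^{S_{n_k}}y|\ge\exp(-512^k)$ for all large $k$. Given $\mathcal T$, the translation parts are independent. Thus $E[e(\langle y,b_n\rangle)|\mathcal T]$ is a product with one factor per step, each of modulus at most one. For large $k$, the factor at time $n_k$ has modulus at most $1/2$. Hence
\begin{equation}\label{eq:kill}
E[e(\langle y,b_n\rangle)\mid\mathcal T]\to0\quad\text{almost surely.}
\end{equation}

Now suppose that $\xi$ is an equivariant point in a compact group as in the theorem. Since $\Z^d$ acts nontrivially by translations, there are a character $\chi$ and a nonzero $y\in\T^d$ with $\chi((v,0)x)=\langle y,v\rangle+\chi(x)$. The function $\Phi(g)=E[e(\chi(g\xi))]$ is bounded and harmonic, and $\Phi(v,i)=e(\langle y,v\rangle)\Phi(0,i)$. Therefore
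$$\Phi(0,i)=E\big[e(\langle(A^\top)^iy,b_n\rangle)\,\Phi(0,i+S_n)\big].$$
Condition on $\mathcal T$ and let $n\to\infty$. By (\ref{eq:kill}) and bounded convergence, $\Phi$ vanishes identically. But $\Phi(w_n)=E[e(\chi(\xi))|\cF_n]$ converges to $e(\chi(\xi))$, which has modulus one. This is a contradiction.

\subsection{The boundary is nontrivial}

We use Erschler's method of conditioning on all but some well separated moves \cite{Er04}.

First, there is an integer $K$ with the following property. If integers $s_i$ are at mutual distance at least $K$, and $u_i\in W_0-W_0$ are not all zero, then the finite sum $\sum_iA^{s_i}u_i$ is nonzero. To see this, choose for each nonzero $u\in W_0-W_0$ a site $s(u)$ with $|\iota(u)_{s(u)}|>\epsilon$. Suppose $u_1\ne0$, apply $\iota$ to the sum, and look at the site $s_1+s(u_1)$. By summability, the other terms contribute less than $\epsilon$ there once $K$ is large.

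Let $Z_n$ be the set of base positions at which a move of type $0$ is made by time $n$. By transience, each step $j$ has the same probability $c>0$ of being of type $0$ with $S_i\ne S_j$ for all $i>j$. Different such steps occur at different positions, so $E|Z_n|\ge cn$.

As a function of $\mathcal T$, select at least $|Z_n|/K$ positions in $Z_n$ at mutual distance at least $K$. For each, select one move of type $0$ made there by time $n$. Condition on $\mathcal T$ and on all unselected increments. The selected moves are then independent and uniform on $W_0$, and different choices give different values of $b_n$. So $H(w_n)\ge(cn/K)\log|W_0|$. By (F1), $\cP$ is nontrivial. This completes the proof of Theorem~\ref{thm:obs}. \hfill$\Box$

\section{Conclusions}

Theorem~\ref{thm:germ} describes the Poisson boundary of every walk of finite entropy on $\Z^d\rtimes_A\Z$ with $A$ hyperbolic, on $BS(1,q)$, and on lamplighter groups with finite abelian lamps. In full generality, the description is a decreasing intersection of explicit $\sigma$-fields. Theorems~\ref{thm:torus} and~\ref{thm:alt} reduce it to a single point of a compact group for a wide class of walks. Theorem~\ref{thm:obs} shows that this reduction can fail.

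The argument does not reach all polycyclic groups. It uses an abelian normal subgroup with a summable and separated embedding. We have no such embedding when $A$ has eigenvalues on the unit circle, or when a group of units of rank at least two acts on a ring of integers. Those groups, and measures of infinite entropy, are left open here.

\appendices

\section{The examples are homoclinic modules}\label{app:ex}

\emph{The torus.} The map $\iota$ commutes with $A$. Suppose $\iota(v)=0$. Then $\pi_-v$ and $\pi_+v$ are integer vectors whose forward and backward orbits, respectively, tend to zero. Both must vanish, so $\iota$ is injective. By (\ref{eq:key}), there are $C$ and $\kappa<1$ with
$$|A^s\iota(v)|\le\min(1/2,\ C|v|\kappa^{|s|})\qquad(s\in\Z).$$
Summing over $s$ gives $\|\iota(v)\|_1\le C'\log(2+|v|)$.

For separation, choose $\epsilon$ with $\epsilon(1+\|A\|)<1$, using the operator norm for the maximum norm. Suppose $|A^sx|\le\epsilon$ for all $s$, and take lifts $\tilde x_s\in\R^d$ of $A^sx$ of norm at most $\epsilon$. Each $\tilde x_{s+1}-A\tilde x_s$ is an integer vector of norm less than one, hence zero. So $(\tilde x_s)$ is a bounded orbit of a hyperbolic matrix, and $x=0$.

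\emph{The solenoid.} The map $\iota$ is equivariant. For $v\ne0$, there is a least $s$ with $q^{-s}v\notin\Z$, and at this site $|\iota(v)_s|\ge1/q$. This gives injectivity and separation. For a single digit, $v=cq^i$ with $0<c<q$, we have $\|\iota(v)\|_1\le\sum_{j\ge1}cq^{-j}\le1$. Subadditivity gives the stated bound.

\emph{Lamps.} Both properties are immediate.

\emph{Expansive actions.} By \cite[Theorem 3.1]{CL}, every expansive action by automorphisms of a compact metrizable abelian group is isomorphic to the action on a closed invariant subgroup of
$$X_f=\{x\in(\T^k)^\Gamma:xf=0\},$$
for some $f\in M_k(\Z\Gamma)$ that is invertible in $M_k(\ell^1(\Gamma))$. Here $xf$ denotes right convolution. Let $\|f\|$ be the sum of the absolute values of all coefficients of $f$.

Take $x\in X_f$ and a real lift $\tilde x$ with $|\tilde x_s|=|x_s|$ at each site. Then $\tilde xf$ is integer valued, and $\tilde x=(\tilde xf)f^{-1}$. If $\|x\|_\infty<1/\|f\|$, then $\tilde xf=0$, so $x=0$. Thus every subgroup of $X_f$ is separated. If $x$ is homoclinic, then $\tilde xf$ tends to zero at infinity, so it has finite support. Thus the homoclinic points are summable, and there are countably many of them. \hfill$\Box$

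\section{Proof of Lemma~\ref{lem:bias}}\label{app:bias}

This is the usual random construction of a set of small bias; compare \cite{AR}. Let $R=\lceil\exp(T+1)\rceil$, and let $v$ be uniform on $\{-R,\ldots,R\}^d$. For $|y|\ge\exp(-T)$, the bound for the Dirichlet kernel gives
$$|E[e(\langle y,v\rangle)]|\le\frac1{2(2R+1)|y|}<\frac18 .$$
Let $W$ consist of $m$ independent copies $v_1,\ldots,v_m$ of $v$ and their negatives. The average in the lemma is then $m^{-1}\sum_i\cos(2\pi\langle y,v_i\rangle)$, which is $2\pi dR$-Lipschitz in $y$.

The set $\{y:|y|\ge\exp(-T)\}$ contains a net of mesh $1/(16\pi dR)$ with at most $\exp(CT)$ points, where $C$ depends only on $d$. At each net point, Hoeffding's inequality bounds the probability of a deviation from the mean greater than $1/4$ by $2\exp(-m/32)$. If $m$ is a large enough multiple of $T$, there is a choice with no such deviation. For that choice, the average is at most $1/8+1/4+1/8$ in modulus on the whole set. \hfill$\Box$

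\end{document}
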